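# The ascending chain condition for real log canonical thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Real log canonical thresholds in $n$ variables satisfy the ascending chain condition if and only if $n\le 3$. In three variables this holds even for $\mathcal C^\infty$ functions, whose thresholds turn out to be rational and determined by the Taylor series. For $n\ge4$, every rational number in $(0,(2n-5)/4]$ is the threshold of a polynomial, and every real number in this interval is the threshold of a smooth function. For $n\ge5$, rationality and the chain condition hold above $(2n-5)/4$.

## 1. Introduction

We determine the dimensions in which real log canonical thresholds satisfy the ascending chain condition (ACC), that is, admit no strictly increasing sequence. The threshold $c(f)$ of a germ $f$ at $0\in\mathbb R^n$ is the supremum of the $\delta$ for which $|f|^{-\delta}$ is integrable near $0$. It governs the volume of the sublevel sets of $f$, and is also called the critical integrability index.

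For holomorphic functions, ACC was conjectured by Shokurov and proved by de Fernex, Ein and Mustaţă [dFEM]; see [HMX] for singular varieties. The real case is less well understood, largely because the threshold is not semicontinuous (Varchenko [V]; see Jaudon [J] for a recent comparison of the two theories). Collins [C] proved ACC for real-analytic functions of two variables, and Greenblatt [G1] computed the thresholds of smooth functions of two variables. As far as we know, ACC has been open for every $n\ge3$, as has the rationality of $c(f)$ for smooth $f$.

Put $\theta_n=(2n-5)/4$. We prove the following.

1. If $n\le3$, the thresholds of smooth germs are rational, depend only on the Taylor series, and satisfy ACC (Theorem 5.1).
2. If $n\ge4$, the thresholds of polynomials include all rational numbers in $(0,\theta_n]$. Those of any non-quasianalytic Denjoy–Carleman class include the whole interval (Theorem 3.2).
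3. The number $\theta_n$ is optimal for $n\ge5$, and for nonnegative functions when $n=4$ (Theorem 5.2).

For functions of four variables that change sign, we do not decide what happens in $(3/4,1]$.

Bierstone and Milman [BM] observed that desingularization rests on the operations of differential calculus together with the absence of flat functions; their theorem gives rationality in quasianalytic classes (Proposition 2.5). To treat smooth functions, we pass from a sequence of germs to a single Taylor series over a larger field (Section 4). Coordinate changes and weighted blowings-up are computed for that series and then applied to the smooth functions themselves (Section 6). The discarded terms are hard to control only in thin horns around finitely many arcs. There they perturb a function of one variable fewer, and the outcome depends on whether integrals are stable in that dimension. The proof is completed in Section 7.

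Several ideas are borrowed. Limits of power series over an ultrapower were introduced in this subject by de Fernex and Mustaţă [dFM]; see also Kollár [Ko]. Deducing ACC from semicontinuity under perturbations of high order follows [dFEM]. Stability in two variables is due to Karpushkin [Ka], and Phong, Stein and Sturm [PSS] used two-dimensional estimates to study stability in three variables. The examples of Section 3 are built on Varchenko's counterexample to semicontinuity.

## 2. Thresholds of smooth functions

**Definition 2.1.** For a continuous germ $f$ at $0\in\mathbb R^n$, let
$$c(f):=\sup\{\delta\ge0:\ |f|^{-\delta}\text{ is integrable near }0\}.$$
Let $T_n$ be the set of the $c(f)$, where $f$ is smooth, $f(0)=0$, and $f$ is not flat. Let $T_n^{\rm pol}$ be the subset given by polynomials.

We will use three elementary facts about smooth germs vanishing at $0$.

**(2.2)** If $f$ has order $\nu$, then $1/\nu\le c(f)\le n/\nu$. If $f$ is flat, then $c(f)=0$.

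**(2.3)** If $f$ changes sign in every neighbourhood of $0$, then $c(f)\le1$.

**(2.4)** If $g\ge0$, then $c(z^2+g(y))=\frac12+c(g)$.

For (2.3), integrate over an open family of parallel segments, each containing a zero. For (2.4), integrate first in $z$.

Let $m=\{m_k\}$ be a logarithmically convex sequence. The Denjoy–Carleman class $\mathcal C_m$ consists of the functions that locally satisfy $|\partial^\alpha f|\le AB^{|\alpha|}\alpha!\,m_{|\alpha|}$. It is a ring containing the polynomials.

**Proposition 2.5.** *If $\mathcal C_m$ is quasianalytic and $f\in\mathcal C_m$ is a nonzero germ with $f(0)=0$, then $c(f)$ is rational.*

*Proof.* Apply [BM, Theorem 5.12] in the class generated by the shifts of $m$. A neighbourhood of $0$ is covered by the images of finitely many coordinate boxes, centred over $0$, in which $f$ and the Jacobian determinant are units times monomials $y^\alpha$ and $y^\beta$. Then $c(f)$ is the least of the ratios $(\beta_j+1)/\alpha_j$. ∎

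**Definition 2.6.** A real polynomial $P$ in $k$ variables is *$\tau$-stable* if, for each $0<\delta<\tau$, the integral $\int_{[-1,1]^k}|g|^{-\delta}$ is bounded as $g$ ranges over some neighbourhood of $P$ in $\mathcal C^\infty([-1,1]^k)$.

We need the following weak form of Karpushkin's theorem ([Ka]; see also [PSS], [G2]). *Let $P$ be a real polynomial in two variables, let $\tau\le1$, and suppose that $|P|^{-\delta}$ is locally integrable on $\mathbb R^2$ for all $\delta<\tau$. Given $\delta<\tau$ and $N\ge\deg P$, there is a constant $C$ such that*
$$\operatorname{area}\{u\in[-1,1]^2:\ |Q(u)|\le h\}\le Ch^\delta,\qquad h>0,$$
*for all polynomials $Q$ of degree at most $N$ sufficiently close to $P$.*

**Lemma 2.7.**

1. *A nonzero polynomial of degree at most $m$ is $1/m$-stable, where $1/0=\infty$.*
2. *A polynomial $P$ as in Karpushkin's theorem is $\tau$-stable.*
3. *If $P(y)$ is $\tau$-stable, $\tau>0$ and $a\ne0$, then $az^2+P(y)$ is $\min(1,\frac12+\tau)$-stable.*

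*Proof.* (1) Some directional derivative of order at most $m$ is a nonzero constant. Apply van der Corput's sublevel estimate on lines in that direction.

(2) Choose $\delta<\delta'<\tau$ and $N\ge\deg P$ with $\delta'-2/N>\delta$. For $h<1$, cover $[-1,1]^2$ by $O(h^{-2/N})$ squares of side $h^{1/N}$. On each square, $g$ differs by $O(h)$ from a Taylor polynomial of degree $N$, which is close to $P$. Hence $\{|g|\le h\}$ has area $O(h^{\delta'-2/N})$.

(3) We may assume $\frac12<\delta<1$. If $g$ is close to $az^2+P$, then $\partial g/\partial z=0$ defines a hypersurface $z=\varphi(y)$, and $g_1(y):=g(\varphi(y),y)$ is close to $P$. A change of the variable $z$, with derivative bounded above and below, gives $g=\pm z^2+g_1(y)$. Therefore $\int|g|^{-\delta}dz\le C|g_1(y)|^{1/2-\delta}$. ∎

## 3. Failure of the chain condition

**Lemma 3.1.** *Let $\ell\in\{3,4\}$, let $k\ge2$ be an integer, and let $1/k<\delta<\ell/(2k)$. Fix a ball $B$ centred at $0\in\mathbb R^\ell$. For small $r\in\mathbb R$ and small $\eta\ge0$, put*
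$$I(r,\eta)=\int_B\big|(|x|^2-r)^k+\eta\big|^{-\delta}dx .$$
*Then $I$ is bounded for $r\le0$, and $I\asymp1+r^{(\ell-2)/2}\eta^{1/k-\delta}$ for $r,\eta>0$.*

*Proof.* Where $|x|^2\ge2r$, the integrand is at most $C|x|^{-2k\delta}$, which is integrable. Elsewhere put $s=|x|^2-r$. The radial measure is a constant times $|x|^{\ell-2}ds\le Cr^{(\ell-2)/2}ds$. Since $1/k<\delta<1$,
$$\int_{\mathbb R}|s^k+\eta|^{-\delta}ds=C\eta^{1/k-\delta}.$$
This gives the upper bound. For the lower bound, note that $I\gtrsim1$, and integrate over $0\le s\le\eta^{1/k}$. ∎

**Theorem 3.2.** *Let $n\ge4$. Every rational number in $(0,\theta_n]$ belongs to $T_n^{\rm pol}$. If $\mathcal C_m$ is not quasianalytic, every real number in $(0,\theta_n]$ is the threshold of a germ of class $\mathcal C_m$.*

*Proof.* Let $\ell,k$ be as above and let $c\in(1/k,\ell/(2k))$. We first realize $c$ by a function of $\ell+1$ variables,
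$$f(x,w)=(|x|^2-r(w))^k+\eta(w).$$

If $c$ is rational, choose positive integers $a,b$ with
$$c=\frac1k+\frac{(\ell-2)a+2}{4b},$$
and take $r=w^a$, $\eta=w^{2b}$. For $\delta$ near $c$, Lemma 3.1 shows that $|f|^{-\delta}$ is integrable exactly when $\frac{(\ell-2)a}2+2b(\frac1k-\delta)>-1$, that is, when $\delta<c$.

For arbitrary $c$, define a real number $b>k$ by $c=\frac1k+\frac{\ell-2}{2b}$. Since $\mathcal C_m$ is not quasianalytic, there are functions $0\le\chi_j\le1$, supported in $(2^{-j-1},2^{-j})$ and equal to $1$ on an interval $I_j$, with $|\chi_j^{(\nu)}|\le A_j\nu!\,m_\nu$ for all $\nu$ [Hö, Theorems 1.3.5, 1.4.2]. Choose $0<\varepsilon_j\le\min(|I_j|^j,2^{-j}/A_j)$, and set
$$r=\sum\varepsilon_j\chi_j,\qquad \eta=\sum\varepsilon_j^b\chi_j .$$
Then $f\in\mathcal C_m$ and $\eta\ge r^b$. If $1/k<\delta<c$, it follows that $I(r(w),\eta(w))$ is bounded. If $\delta$ is slightly greater than $c$, its integral over $I_j$ is at least a constant times $|I_j|\varepsilon_j^{-b(\delta-c)}$, which tends to infinity. Thus $c(f)=c$.

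It remains to cover $(0,\theta_n]$.

- Taking $\ell=3$ and $k\ge3$ gives $(0,\frac12)$.
- Taking $\ell=4$, $k=2$ and adding $j$ squares, $0\le j\le n-5$, gives $(\frac{j+1}2,\frac{j+2}2)$, by (2.4).
- Taking $\ell=3$, $k=2$ and adding $n-4$ squares gives $(\frac{n-3}2,\theta_n)$.

Multiples of $\frac12$ are thresholds of sums of squares. Finally, $\theta_n$ is the threshold of $|x|^4+|z|^2$, where $x\in\mathbb R^3$ and $z\in\mathbb R^{n-4}$. ∎

For instance,
$$c\big((x_1^2+x_2^2+x_3^2-w^a)^2+w^{4a+10}\big)=\frac12+\frac{a+2}{8a+20},$$
which increases strictly to $5/8$.

Proposition 2.5 and Theorem 3.2 together give:

**Corollary 3.3.** *Let $n\ge4$. The germs of class $\mathcal C_m$ vanishing at $0\in\mathbb R^n$ all have rational thresholds if and only if $\mathcal C_m$ is quasianalytic.*

## 4. Limits of sequences of germs

Fix a nonprincipal ultrafilter on $\mathbb N$. A property holds for *almost all* $i$ if it holds on a member of the ultrafilter. Limits in $i$ are taken along the ultrafilter. Let $K$ be the real closed field of sequences of real numbers, modulo equality for almost all $i$.

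A polynomial $P$ over $K$ is represented by real polynomials $P_i$ of bounded degree. Any finite list of first-order statements about its coefficients holds for almost all $P_i$.

A sequence $(f_i)$ of smooth germs determines a series $F\in K[[x]]$, whose coefficients are the sequences of Taylor coefficients of the $f_i$. This construction respects sums, products and derivatives.

**Lemma 4.1.** *If the $Q_i$ are nonzero real polynomials of bounded degree vanishing at $0$, then $c(Q_i)$ equals a fixed rational number for almost all $i$.*

*Proof.* Take an embedded resolution of the corresponding polynomial $Q\in K[x]$. It spreads out to a simultaneous resolution over a finitely generated $\mathbb Q$-subalgebra of $K$. This algebra is finitely presented, so it specializes to $\mathbb R$ for almost all $i$. We obtain resolutions of the $Q_i$ with the same multiplicities of the function and of the Jacobian. As in Proposition 2.5, $c(Q_i)$ belongs to a fixed finite set of rational numbers. ∎

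**Theorem 4.2.** *Let $f_i$ be smooth germs vanishing at $0\in\mathbb R^n$, and let $\lambda=\lim c(f_i)$. Assume one of the following:*

- *(A) $n=3$ and $\lambda>0$;*
- *(B) $n=4$, each $f_i$ is nonnegative and of order at least $4$, and $\lambda>3/4$.*

*Then there are a positive integer $L$ and $\tau\in\mathbb Q\cup\{\infty\}$ such that $\lambda\le\tau$ and, for almost all $i$,*
$$c(f_i)\ \ge\ \min\big\{\tau,\ c(|f_i|+|x|^L)\big\}.$$
*In case (A), $L$ and $\tau$ depend only on $F$, and $\tau\in T_2^{\rm pol}\cup\{\infty\}$.*

The proof is given in Section 7. Write $j^Lf$ for the Taylor polynomial of $f$ of degree $L$. Then
$$c(|f_i|+|x|^L)=2c\big((j^Lf_i)^2+|x|^{2L}\big).$$
By Lemma 4.1, this equals a fixed rational number $\rho$ for almost all $i$. The number $\rho$ depends only on $F$ and $L$.

**Corollary 4.3.** *Under the hypotheses of Theorem 4.2, $\lambda=\min(\tau,\rho)$ is rational, and $c(f_i)\ge\lambda$ for almost all $i$. If $\lambda\ne\tau$, then $c(f_i)=\lambda$ for almost all $i$.*

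*Proof.* We have $\min(\tau,\rho)\le c(f_i)\le\rho$ for almost all $i$, and $\lambda\le\tau$. ∎

## 5. The ascending chain condition

**Theorem 5.1.** *Let $n\le3$. The threshold of a smooth germ depends only on its Taylor series. The set $T_n$ consists of rational numbers and satisfies ACC. Moreover, $T_3=T_3^{\rm pol}$, and every positive accumulation point of $T_3$ lies in $T_2^{\rm pol}$.*

*Proof.* By adding variables we may take $n=3$. A strictly increasing sequence $c(f_i)$ would have $c(f_i)<\lambda$ for all $i$, contrary to Corollary 4.3. If the $c(f_i)$ are distinct and $\lambda>0$, the corollary gives $\lambda=\tau\in T_2^{\rm pol}$.

Flat germs have threshold $0$. If $f(0)=0$ and $f$ is not flat, the constant sequence $f_i=f$ gives $c(f)=\min(\tau,\rho)$. This number is rational and is determined by the Taylor series.

The sequence $j^if$ has the same series $F$, and its thresholds are bounded below by (2.2). So either $c(f)=\tau\in T_2^{\rm pol}$, or $c(f)=c(j^if)$ for almost all $i$. ∎

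**Theorem 5.2.** *If $n\ge5$, then $T_n\cap(\theta_n,\infty)$ consists of rational numbers and satisfies ACC. For $n=4$, the same is true of the thresholds greater than $\theta_4=3/4$ of nonnegative germs, and of $T_4\cap(1,\infty)$.*

*Proof.* By (2.3), we may assume in every case that $f\ge0$. The splitting lemma gives coordinates in which
$$f=|z|^2+g(y),\qquad z\in\mathbb R^{n-k},\quad y\in\mathbb R^k,$$
where $g\ge0$ has order at least $3$, and hence at least $4$. Thus
$$c(f)=\frac{n-k}2+c(g),\qquad c(g)\le\frac k4,$$
with $c(g)=0$ if $k=0$. The inequality $c(f)>\theta_n$ says that $c(g)>(2k-5)/4$. This forces $k\le4$.

If $k\le3$, then $c(g)\in T_3\cup\{0\}$. If $k=4$, then $c(g)>3/4$. The thresholds of such germs $g$ are rational and satisfy ACC, by case (B) of Corollary 4.3 applied to constant and to increasing sequences. A finite union of translates of sets satisfying ACC again satisfies ACC. ∎

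**Remark 5.3.** The examples of Theorem 3.2 with thresholds just below $\theta_n$ are nonnegative. The following question remains: *Does $T_4\cap(3/4,1]$ satisfy ACC?* Our method would require, in particular, an analogue of Lemma 6.2 for series of order $3$ in three variables.

## 6. Blowing up along a formal arc

We keep the notation $f_i$, $F$, $\lambda$, and assume $F\ne0$. From now on, implied constants and neighbourhoods of $0$ may depend on $i$ and $\delta$. Exponents depend on neither.

Let $\mathbb K=\bigcup_qK((t^{1/q}))$ be the real closed field of Puiseux series, with the valuation given by the order in $t$. Write $x=(x',x_n)$. An *arc* is a substitution
$$x'=\gamma(t),\qquad x_n=\sigma t^e,$$
where $\gamma\in(tK[[t]])^{n-1}$, $\sigma=\pm1$ and $e\ge1$. Its *transverse series* is
$$G(y):=F(\gamma(t)+y,\sigma t^e)\in K[[t,y]]\subset\mathbb K[[y]].$$
This series is nonzero. We write $\gamma_i$ for the real polynomial maps representing a truncation of $\gamma$ of sufficiently high order. The *horn of exponent* $E$ is the germ at $0$ of
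$$\{(x',\sigma t^e):\ t>0,\ |x'-\gamma_i(t)|\le t^E\},$$
where we use the maximum norm.

Suppose that $G(0)=0$. A *frame* for $G$ consists of a formal coordinate change $\phi$ over $\mathbb K$ and positive rational weights $w=(w_1,\dots,w_{n-1})$ such that every monomial of $G\circ\phi$ has weight at least $1$. Put $|w|=\sum w_j$.

Let $G_0$ be the part of $G\circ\phi$ of weight $1$, and let $v$ be the least valuation of its coefficients. The *reduced form* of the frame is
$$P:=(t^{-v}G_0)|_{t=0}\in K[y].$$
If $G_0=0$, we put $v=0$ and $P=0$.

**Lemma 6.1.** *For every frame:*

1. *$\lambda\le|w|$.*
2. *If all $f_i\ge0$, then $P_i\ge0$ for almost all $i$.*
3. *Suppose that $P_i$ is $\tau$-stable for almost all $i$. Then there are integers $E,L$, depending only on $F$, the arc and the frame, with the following property for almost all $i$: if $\delta<\tau$ and $(|f_i|+|x|^L)^{-\delta}$ is integrable near $0$, then $|f_i|^{-\delta}$ is integrable on the horn of exponent $E$.*

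*Proof.* Since the weights are positive, truncating $\phi$ at a high degree does not change the terms of weight at most $1$. So assume that $\phi$ is polynomial. Choose $C>0$ such that the coefficients of $\phi$, and of the inverse of its linear part, have valuation at least $-C$. For a large integer $M$, put
$$\Psi(t,u)=\big(\gamma(t)+\phi(t^{Mw_1}u_1,\dots,t^{Mw_{n-1}}u_{n-1}),\ \sigma t^e\big).$$

The coefficient of $y^\alpha$ in $G\circ\phi$ has valuation at least $-C|\alpha|$. There is $\varepsilon>0$ such that $w\cdot\alpha>1$ implies $w\cdot\alpha\ge1+\varepsilon|\alpha|$. Hence, for large $M$,
$$F\circ\Psi=t^{M+v}\big(P(u)+\text{terms of positive order in }t\big).$$

This identity persists when $F$, $\gamma$ and the coefficients of $\phi$ are truncated at sufficiently high orders. It then becomes a polynomial identity in $t^{1/q}$ and $u$, for some $q$, and so specializes for almost all $i$. Let $\Psi_i$ be the resulting real maps, for small $t>0$ and $u\in[-1,1]^{n-1}$.

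The map $\Psi_i$ and all its $u$-derivatives are $O(t)$. A Taylor remainder of $f_i$ of order $N$ therefore contributes $O(t^N)$ to $f_i\circ\Psi_i$ and to each of its $u$-derivatives. Consequently,
$$t^{-M-v}f_i\circ\Psi_i(t,\cdot)\longrightarrow P_i\quad\text{in }\mathcal C^\infty([-1,1]^{n-1})\quad\text{as }t\to0.$$
Since $P_i$ is weighted homogeneous, this proves (2).

On the ball $|y|\le t^{2C+1}$, the specialization of $\phi$ is its linear part composed with a map that tends to the identity in $\mathcal C^1$. For large $M$, it follows that:

- $\Psi_i$ is injective;
- its Jacobian is comparable to $t^{M|w|+v'}$, with $v'$ independent of $M$;
- its image contains the horn of any exponent $E>M\max w_j+C$.

If $|f_i|^{-\delta}$ is integrable, then
$$\int_0t^{M|w|+v'-\delta(M+v)}\,dt<\infty. \tag{$*$}$$
Thus $\lambda\le(M|w|+v'+1)/(M+v)$. Letting $M\to\infty$ gives (1).

For (3), fix $M$ and take $L\ge M+v$. Then $|f_i|+|x|^L\lesssim t^{M+v}$ on the image of $\Psi_i$, so the hypothesis implies $(*)$. By stability,
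$$\int|f_i\circ\Psi_i(t,u)|^{-\delta}du\lesssim t^{-\delta(M+v)}$$
for small $t$, and the conclusion follows. ∎

The first half of the next proof is Varchenko's construction of adapted coordinates [V]. The second half makes sure that the threshold does not drop when we set $t=0$.

**Lemma 6.2.** *Let $G\in\mathbb K[[y_1,y_2]]$ be nonzero, with $G(0)=0$. There is a rational number $d\ge1$ such that:*

1. *$G$ has frames with $|w|$ arbitrarily close to $1/d$.*
2. *$G$ has a frame whose reduced form satisfies, for almost all $i$: $c(P_i)=1/d$, and $P_i$ is $1/d$-stable.*

*Proof.* In given coordinates, let $(d,d)$ be the point where the diagonal meets the boundary of the Newton polygon. A supporting line at this point, slightly tilted if necessary, gives (1). We will change coordinates until (2) holds as well.

*Case I: $(d,d)$ is a vertex or lies on an unbounded edge.* There is then a vertex $(a,b)$ with $\max(a,b)=d$. Choose weights that single out this vertex. Then $P$ is a nonzero multiple of $y_1^ay_2^b$, and Lemma 2.7(2) applies.

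*Case II: $(d,d)$ is interior to a compact edge.* Let $w$ be the weights of this edge, so that $|w|=1/d$. We may assume $w_1\le w_2$. Write $w_2/w_1=p/q$ in lowest terms.

Over $\mathbb K(\sqrt{-1})$, the form $G_0$ is a constant times a product of factors $y_1$, $y_2$ and $y_2^q-cy_1^p$ with $c\neq0$. The multiplicities of $y_1$ and $y_2$ are less than $d$. Since $w_2\ge1/(2d)$, the other multiplicities have sum at most $2d/q$.

Suppose that some factor has multiplicity $\mu>d$. Then $q=1$ and the factor is unique, so $c\in\mathbb K$. Replace $y_2$ by $y_2+cy_1^p$. The face of weight $1$ now ends on the right at a vertex $(a,\mu)$ with $a<\mu$. If we are again in Case II, the new edge lies to the right of this vertex, so $w_2/w_1$ has increased.

If this step repeats indefinitely, the integers $p$ tend to infinity, and the substitutions converge formally. The multiplicities $\mu$ do not increase, so the vertex $(a,\mu)$ is eventually constant. In the limit coordinates, every exponent $(\alpha,\beta)$ satisfies $\alpha+p\beta\ge a+p\mu$ for arbitrarily large $p$. Thus $\beta\ge\mu$, and we are in Case I.

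We may therefore assume that we are in Case II and that all factors of $G_0$ have multiplicity at most $d$. In particular, $d\ge1$. We arrange the same bound for the factors of $P$.

Suppose that $q\ge2$. Let $a_\beta$ be the coefficient of the term of $G_0$ of degree $\beta$ in $y_2$. Choose $s\in\mathbb Q$ so that the minimum of $\operatorname{ord}a_\beta+s\beta$ is attained both at some $\beta\le d$ and at some $\beta\ge d$. After replacing $y_2$ by $t^sy_2$, the multiplicities of $y_1$ and $y_2$ in $P$ are at most $d$. The other multiplicities are at most $2d/q\le d$.

Suppose that $q=1$. Write
$$G_0=c_0\,y_1^a\prod_{j=1}^\nu(y_2-c_jy_1^p),\qquad d<\nu\le2d,$$
where some $c_j$ may vanish. Take a closed valuation disc of least radius that contains more than $d$ of $c_1,\dots,c_\nu$, counted with multiplicity. It is not a point. It shares a root with its conjugate because $\nu\le2d$. Hence it equals its conjugate, and has a centre $c\in\mathbb K$.

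A substitution $y_2\mapsto t^sy_2+cy_1^p$ turns this disc into the unit disc. Then, up to a constant,
$$P=y_1^{a'}\prod_{j=1}^{\nu'}(y_2-\bar c_jy_1^p),\qquad \nu'>d.$$
Since $P$ has weight $1$, we get $a'<d$. By minimality of the disc, no residue $\bar c_j$ occurs more than $d$ times.

In both cases, almost every $P_i$ is weighted homogeneous of weight $1$, with $|w|=1/d$ and all multiplicities at most $d$. Weighted polar coordinates show that $|P_i|^{-\delta}$ is locally integrable for $\delta<1/d$, and that $c(P_i)=1/d$. Apply Lemma 2.7(2). ∎

A prime ideal is *real* if its residue field can be ordered. We use the formal curve selection lemma ([L]; [ABR, Chapter VII]): *if $\mathfrak p\subset K[[x]]$ is a real prime and $h\notin\mathfrak p$, then some local $K$-homomorphism $K[[x]]\to K[[t]]$ annihilates $\mathfrak p$ but not $h$.*

**Lemma 6.3.** *Let $\mathfrak p$ be a real prime of height $r<n$. After renumbering the variables, there are an arc and formal coordinates $y$ over $\mathbb K$ such that the transverse series of all elements of $\mathfrak p$ lie in $(y_1,\dots,y_r)$.*

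*Proof.* By the Jacobian criterion, there are $p_1,\dots,p_r\in\mathfrak p$ and $h\notin\mathfrak p$ such that $h\mathfrak p\subset(p_1,\dots,p_r)$ and $h$ is a multiple of an $r\times r$ Jacobian minor of the $p_j$. We may also assume that $x_n\notin\mathfrak p$ and that $x_n$ divides $h$.

Curve selection and a change of parameter give an arc on which $\mathfrak p$ vanishes and $h$ does not. The differentials $dp_j$ are independent along this arc. They annihilate its tangent vector, whose last component is nonzero, so their restrictions to $dx_n=0$ are still independent. The transverse series of the $p_j$ can therefore be taken as $y_1,\dots,y_r$. That of $h$ is a unit. ∎

## 7. Proof of Theorem 4.2

By (2.2), the hypothesis $\lambda>0$ implies $F\ne0$. We first find an ideal $J\subset K[[x]]$, generated by differential expressions in $F$, which is contained in no real prime of dimension at least $2$. We then integrate separately near its real zeros and away from them.

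### The ideal in case (A)

Let $J_m=(\partial^\alpha F:|\alpha|\le m)$. This is the unit ideal for large $m$. Take the least $m$ such that no real prime of dimension at least $2$ contains $J_m$. Put $J=J_m$ and $\tau_0=1/m$.

We claim that $\lambda\le\tau_0$. If $m\ge1$, then $J_{m-1}$ lies in a real prime of height $1$. Lemma 6.3 gives an arc whose transverse series is divisible by $y_1^m$. The weights $(1/m,\varepsilon)$ and Lemma 6.1(1) prove the claim.

For any arc with $G(0)=0$, put $\tau_\gamma=1/d$, with $d$ as in Lemma 6.2. Then $\lambda\le\tau_\gamma$, $\tau_\gamma\in T_2^{\rm pol}$, and some frame has $\tau_\gamma$-stable reduced forms $P_i$.

### The ideal in case (B)

Let $J$ be generated by $F$, its first derivatives and the $2\times2$ minors of its Hessian. Put $\tau_0=1$. Then $\lambda\le\tau_0$, by (2.2).

Consider any arc with $G(0)=0$, and let $\nu$ be the order of $G$. Apply Lemma 6.1 with all weights equal to $1/\nu$. Part (2) shows that $\nu$ is even, and part (1) gives $\lambda\le3/\nu$. Hence $\nu=2$. In suitable formal coordinates,
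$$G=az^2+H(y_1,y_2),\qquad a\in\mathbb K\setminus\{0\}.$$

*In no coordinates $(y_1,y_2)$ is $H$ divisible by $y_1^3$.* Indeed, if $y_1^4$ divides $H$, the weights $(\frac12,\frac14,\varepsilon)$ for $(z,y_1,y_2)$ give $\lambda\le3/4$. If $y_1^3$ is the exact power dividing $H$, choose weights that single out the vertex $(3,\beta)$ of its Newton polygon, and give $z$ weight $1$. The reduced form is then a nonzero multiple of $y_1^3y_2^\beta$, contrary to Lemma 6.1(2).

Suppose that $J$ lies in a real prime of dimension at least $2$. Lemma 6.3 gives an arc, and a smooth formal curve in the transverse space, along which $G$ and $dG$ vanish and the Hessian of $G$ has rank at most $1$. This curve lies in $z=0$, and $H$ vanishes along it together with its first and second derivatives. We have just excluded this, so $J$ has the required property.

For any arc with $G(0)=0$, apply Lemma 6.2 to $H$, which is nonzero. Give $z$ weight $\frac12$, and multiply $z$ by a power of $t$ so that the reduced form of $G$ becomes $a'z^2+P(y)$ with $a'\ne0$. Put
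$$\tau_\gamma=\min\Big(1,\frac12+\frac1d\Big).$$
Then $\lambda\le\tau_\gamma$ by Lemma 6.1(1), and the reduced forms are $\tau_\gamma$-stable by Lemma 2.7(3).

### The horns

The real radical of $J$ is the intersection of the real primes containing $J$. Equivalently, it consists of the $b$ such that $b^{2k}$ plus a sum of squares lies in $J$, for some $k$.

The quotient by this radical is zero or has dimension at most $1$. After a linear change of $x$ with rational coefficients, it is finite over $K[[x_n]]$. The radical therefore contains, for each $j<n$, a distinguished polynomial $b_j\in K[[x_n]][x_j]$.

For a suitable $e$ and each $\sigma=\pm1$, Puiseux's theorem gives
$$b_j(\sigma t^e,x_j)=\prod_l\big(x_j-\xi_{jl}(t)\big),\qquad \xi_{jl}\in tK(\sqrt{-1})[[t]].$$
Consider the finitely many arcs
$$\gamma=(\operatorname{Re}\xi_{1l_1},\dots,\operatorname{Re}\xi_{n-1,l_{n-1}}),\qquad x_n=\sigma t^e .$$

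We have defined $\tau_\gamma$ when $G(0)=0$. If $G(0)\ne0$, put $\tau_\gamma=\infty$. In that case, if $G(0)$ has valuation $v$, then $|f_i|\asymp t^v\gtrsim|x|^v$ on the horn of exponent $v+1$. So the conclusion of Lemma 6.1(3) holds trivially.

Let $\tau$ be the minimum of $\tau_0$ and these finitely many $\tau_\gamma$. Then $\lambda\le\tau$. Choose $E$ and $L$ so that Lemma 6.1(3) applies to all these arcs. We are free to increase $L$.

### An inequality outside the horns

Let $D_1F,\dots,D_sF$ be the generators of $J$ specified above. We claim that there is an integer $L_1$ such that, for almost all $i$,
$$\sum_l|D_lf_i(x)|\gtrsim|x|^{L_1} \tag{7.1}$$
for small $x$ outside the horns of exponent $E$.

Truncate, at a high order $N$, the identities expressing that the $b_j$ lie in the real radical. This gives
$$|b_{j,i}(x)|^{2k}\lesssim\sum_l|D_lf_i(x)|+|x|^N,$$
with $k$ independent of $N$. Truncating the roots at order $eN$ gives, for $x_n=\sigma t^e$,
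$$b_{j,i}(x)=\prod_l\big(x_j-\xi_{jl,i}(t)\big)+O(|x|^N).$$

Let $\nu$ be the largest degree of the $b_j$. If $|x'|>Ct$ with $C$ large, the product corresponding to the largest coordinate $x_j$ has modulus $\gtrsim|x|^\nu$. Otherwise $|x|\lesssim t$. Since $x$ lies in none of the horns, there is then an index $j$ such that
$$|x_j-\operatorname{Re}\xi_{jl,i}(t)|>t^E\quad\text{for all }l.$$
The corresponding product has modulus $\gtrsim|x|^{E\nu}$. Taking $L_1=2kE\nu$ and $N>L_1$ proves (7.1).

### Integration outside the horns

Fix an index $i$ for which the preceding finitely many conditions hold, and let $\delta<\tau$. For small dyadic $\varrho$, put
$$\kappa=\varrho^{L_1},\qquad r=\varrho^{L_1+1}.$$
Cover the shell $\varrho\le|x|\le2\varrho$ by a grid of cubes of side $r$. Let $B$ be a cube containing a point $x_0$ of the shell outside the horns. We will show that, for $L$ sufficiently large in terms of $L_1$ (and of $m$, in case (A)),
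$$\int_B|f_i|^{-\delta}\lesssim\int_{B^*}(|f_i|+|x|^L)^{-\delta}, \tag{7.2}$$
where $B^*$ is a bounded dilate of $B$.

In case (A), put
$$S=\max_{|\alpha|\le m}r^{|\alpha|}|\partial^\alpha f_i(x_0)|.$$
By (7.1), $S\gtrsim\kappa r^m$. On $[-1,1]^n$, the function $f_i(x_0+ru)/S$ differs from its Taylor polynomial of degree $m$ by $O(r^{m+1}/S)=O(\varrho)$, and the same holds for each derivative. These Taylor polynomials lie in a compact set of nonzero polynomials. Lemma 2.7(1) shows that the average of $|f_i|^{-\delta}$ over $x_0+r[-1,1]^n$ is $\lesssim S^{-\delta}$. On the same cube, $|f_i|+|x|^L\lesssim S$ if $L\ge(m+1)(L_1+1)$. This proves (7.2).

In case (B), the same argument with $m=1$ applies if $|f_i(x_0)|+|df_i(x_0)|\gtrsim\kappa$. Otherwise, by (7.1), some $2\times2$ minor of the Hessian at $x_0$ has modulus $\gtrsim\kappa$. Since the Hessian is bounded, it has two eigenvalues with $|\mu_1|,|\mu_2|\gtrsim\kappa$.

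Slice $B$ by planes parallel to the corresponding eigenvectors. Cover each slice by non-overlapping rectangles with half-sides $r(\kappa/|\mu_j|)^{1/2}\lesssim r$ in these directions. After rescaling such a rectangle to $[-1,1]^2$, we have
$$\frac{f_i}{\kappa r^2}=A(u)+\frac12(\pm u_1^2\pm u_2^2)+O(\varrho),$$
where $A$ is affine and the error bound holds for each derivative.

Put $S=\kappa r^2\max(1,\|A\|)$. Then $f_i/S$ is close in $\mathcal C^\infty$ to a compact family of polynomials, each of which is either nonzero and affine, or has nondegenerate quadratic part. All of them are $1$-stable, by Lemma 2.7(2). So the average of $|f_i|^{-\delta}$ over the rectangle is $\lesssim S^{-\delta}$. Also $|f_i|+|x|^L\lesssim S$ there, if $L\ge3(L_1+1)$. Summing over the rectangles and integrating over the slices gives (7.2).

The cubes $B^*$, taken over all shells, have bounded overlap. Combining (7.2) with Lemma 6.1(3), we find that $|f_i|^{-\delta}$ is integrable near $0$ whenever
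$$\delta<\min\{\tau,\ c(|f_i|+|x|^L)\}.$$
In case (A), every choice entering $\tau$ and $L$ was made from $F$ alone, and $\tau\in T_2^{\rm pol}\cup\{\infty\}$. This completes the proof. ∎
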